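# A Complete Calculus for Causal Formulas in Graphical Models with Hidden Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Causal inference under unmeasured confounding rests on identities between formulas. An identification functional equals a causal effect, a Verma constraint says that a formula does not depend on one of its arguments, and a robust estimating function has the correct mean when some working models are wrong. The do-calculus is known to find *some* formula for every identifiable effect. We prove that, together with elementary algebra and the laws of probability, it derives *every* identity that a causal graph implies on all finite state spaces under positivity. The result covers all acyclic directed mixed graphs and all linear combinations of formulas built from observational and interventional probabilities by products, quotients and nested summations. Each formula has a unique normal form, and distinct normal forms are linearly independent. Deciding whether a given formula identifies a causal effect is polynomial-time equivalent to graph isomorphism. It therefore takes quasi-polynomial time, and it takes polynomial time for any fixed type of formula. The same procedure decides generalized independence constraints, influence function identities and multiple robustness. The proof removes denominators by passing to a large prime characteristic.

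## 1 Introduction

When treatment and outcome share unmeasured causes, covariate adjustment generally fails, but other functionals of the observed distribution may recover the effect. The *front-door* functional is the best-known example (Pearl, 1995). For general graphs with hidden variables, complete algorithms decide whether an identifying functional exists and return one if it does (Tian and Pearl, 2002; Shpitser and Pearl, 2006; Huang and Valtorta, 2006). These graphs also restrict the observed distribution through generalized independences, or *Verma constraints* (Verma and Pearl, 1990; Richardson et al., 2023).

Statistical practice needs more than one functional. Building on Fulcher et al. (2020) and Bhattacharya and Nabi (2022), Guo, Benkeser and Nabi (2026) express the front-door functional in several parameterizations and list conditions under which each resulting estimator is robust. They test the model through a Verma constraint. They also use that constraint to obtain a family of functionals that identify the same effect with different efficiencies. Each step depends on an identity derived by hand, and they propose extending the program to general mixed graphs. This raises a basic question: which identities does a causal graph imply?

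Existing theory leaves three gaps. First, completeness for identification does not say that a *given* correct formula can be derived, or how to recognize an incorrect one. Second, exact validity criteria have been found one formula at a time. The criterion for adjustment is due to Shpitser, VanderWeele and Robins (2010), and the one for the front-door formula appeared only recently (arXiv:2612.17270). Third, a numerical or algebraic check on fixed state spaces does not establish a nonparametric identity.

This paper closes these gaps. First, we construct a normal form for causal formulas (Section 3). Second, we prove that distinct normal forms are linearly independent, so that the do-calculus is complete for identities (Section 4.1). Third, we determine the complexity of verifying a formula (Section 4.2). Finally, we treat formulas containing arbitrary working models, which makes influence function identities and robustness claims decidable (Section 5). Proofs are in the Supplementary Materials.

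## 2 Causal graphical model

Let $G$ be an acyclic directed mixed graph with vertex set $V$. Write $\mathrm{pa}(C)$ for the set of parents of members of $C\subseteq V$. The *districts* of $C$ are the connected components of the bidirected graph induced on $C$.

A *positive model* assigns a finite state space to each vertex and an independent finite hidden variable $U_e$ to each bidirected edge $e$. Each vertex has a strictly positive kernel $k_v(x_v\mid x_{\mathrm{pa}(v)},(u_e)_{e\ni v})$. Interventional distributions are given by

$$P(x_{V\setminus A}\mid \mathrm{do}(x_A))=\sum_u\prod_e P(u_e)\prod_{v\notin A}k_v .\tag{1}$$

The case $A=\emptyset$ gives the observed distribution.

### 2.1 Formulas and identities

Each vertex has an unlimited supply of *symbols*, such as $a,a',a_0$, which range over its state space. We call that vertex the *sort* of the symbol. A *probability term* is $P(x_S\mid \mathrm{do}(x_A),x_W)$, where $S,A,W$ are disjoint and each of their vertices is given one symbol.

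A *formula* is built from probability terms and the constant $1$ by multiplication, division and summation over symbols, nested to any depth. An *expression* is a finite linear combination of formulas with rational coefficients. Products and summations of expressions are again expressions, by distributivity. An identity between expressions is *valid* if it holds in every positive model, at all values of the free symbols.

Our running example is the anchored front-door graph. Its edges are $Z\to A\to M\to Y$, $Z\to M$ and $A\leftrightarrow Y$, and a covariate $X$ is a parent of every other vertex. In distributional form, the functionals of Guo et al. (2026) are

$$\Psi_{z^*}=\sum_{x,z,m}P(x,z)\,P(m\mid a_0,z,x)\sum_a P(a\mid z^*,x)\,P(y\mid m,a,z^*,x).\tag{2}$$

Identification is the identity $\Psi_{z^*}=P(y\mid\mathrm{do}(a_0))$. The Verma constraint says that the inner sum does not depend on $z^*$.

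An identity is *derivable* if it follows by substitution of equals from these rules.

- **(R1) Algebra.** The laws of addition, multiplication and division; renaming of summation symbols; $\sum_x\sum_{x'}F=\sum_{x'}\sum_xF$; and $\sum_x FH=F\sum_xH$ when $x$ is not free in $F$.
- **(R2) Probability.** Under any intervention, a conditional probability is a ratio of marginals, summing out an outcome symbol gives a marginal, and the empty marginal is $1$.
- **(R3) Do-calculus** (Pearl, 1995). Only Rules 2 and 3 are needed. Both require that $A\cup W$ separate $S$ from $Z$ in a modified graph.
  - Rule 2 states $P(s\mid\mathrm{do}(a,z),w)=P(s\mid\mathrm{do}(a),z,w)$. Its graph omits edges with an arrowhead at $A$ and directed edges out of $Z$.
  - Rule 3, used only with $W=\emptyset$, states $P(s\mid\mathrm{do}(a,z))=P(s\mid\mathrm{do}(a))$. Its graph omits edges with an arrowhead at $A\cup Z$.

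These rules are sound, so every derivable identity is valid.

### 2.2 Prior work on completeness and verification

Shpitser and Pearl (2006) and Huang and Valtorta (2006) show that every identifiable effect can be transformed into some observational formula. Tikka and Karvanen (2017) give algorithms that simplify such formulas. Freni, Henckel and Weichwald (2026) pose the verification of a given formula as a separate problem, and develop a randomized procedure with guarantees for parametric families.

For fixed finite state spaces, Evans (2018) shows that the nested Markov model captures all equality constraints on the observed distribution. No fixed cardinality settles our question. For example, the determinant of the $(k+1)\times(k+1)$ matrix with entries $P(a_i,y_j)$ vanishes whenever $A$ has at most $k$ values, but not in general. Richer languages with summations and inequalities are known to be highly intractable (van der Zander, Bläser and Liśkiewicz, 2023; Ibeling, Icard and Mossé, 2024).

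Without division or normalization, equality of sums of products reduces to isomorphism. This goes back to Lovász (1967); see also Erdős, Lovász and Spencer (1979) and Chaudhuri and Vardi (1993). The difficulty here is that conditioning places sums in denominators, inside further sums. Our treatment borrows the replica idea from statistical physics (Edwards and Anderson, 1975) and the modular form of Lovász's counting argument (Faben and Jerrum, 2015).

## 3 Proposed normal form

### 3.1 Reduction to district factors

Following Tian and Pearl (2002), define $Q[C]=P(x_C\mid\mathrm{do}(x_{\mathrm{pa}(C)\setminus C}))$, with $Q[\emptyset]=1$. It takes one symbol for each vertex of $C\cup\mathrm{pa}(C)$. The next lemma is known (Huang and Valtorta, 2006), and Appendix S1 gives a short proof.

**Lemma 3.1 (District identities).** *The following are derivable.*

- **(C1)** $P(x_S\mid\mathrm{do}(x_A))=\sum_{x_{V\setminus(S\cup A)}}Q[V\setminus A]$.
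- **(C2)** $\sum_{x_v}Q[C]=Q[C\setminus\{v\}]$, *if $v\in C$ has no child in $C$.*
- **(C3)** $Q[C]=\prod_DQ[D]$, *where $D$ ranges over the districts of $C$.*

An *atom* is a term $Q[C]$ in which $C$ forms a single district. *Irreducibles* are defined recursively. Every atom is irreducible, and so is every *block*

$$F=\sum_{B}\ \prod_i F_i^{\,e_i}.\tag{3}$$

Here $B$ is a nonempty finite set of symbols, the *factors* $F_i$ are distinct irreducibles, the $e_i$ are nonzero integers, and conditions (N1)–(N4) below hold. The product is the *body* of $F$ and may be empty. Blocks are identified up to reordering of factors and renaming of bound symbols.

A factor *meets* a set of symbols if one of them is free in it. Join two symbols of $B$ when they are free in a common factor. For a nonempty connected set $S\subseteq B$, define the partial sum

$$F_S=\sum_S\ \prod_{i:\,F_i\text{ meets }S}F_i^{\,e_i}.$$

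The conditions are as follows.

- **(N1)** If $F_i$ is a block, then $e_i<0$.
- **(N2)** Every factor meets $B$, and $B$ is connected.
- **(N3)** No partial sum $F_S$ is one of the factors $F_i$.
- **(N4)** No symbol of $B$ can be summed out by (C2). That is, none occurs only in a single atom $Q[C]$, of exponent one, where it stands for a member of $C$ with no child in $C$.

Every partial sum of a block is again a block. A *normal form* is a finite product of distinct irreducibles with nonzero integer exponents.

### 3.2 The normalization procedure

*Step 1: Translate.* Use (R2), (C1) and (C3) to write every probability term in terms of atoms.

*Step 2: Work outward from the innermost operation.* Products and quotients of normal forms become normal forms once equal irreducibles are collected. To normalize $\sum_xN$ for a normal form $N$, proceed as follows.

*Step 2a: Merge.* Replace each block of positive exponent $e$ by $e$ copies of its body, using fresh bound symbols. Move their summations to the front. This gives a sum of the form (3) that satisfies (N1).

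*Step 2b: Cancel.* Repeat the following two operations, collecting equal factors each time, until neither applies.

- If a partial sum $F_S$ is a factor $F_j$, delete $S$ and the factors that meet it, and increase $e_j$ by one.
- If a symbol violates (N4), sum it out using (C2) and (C3).

*Step 2c: Split.* Move factors that meet no summation symbol outside the sum. Split the rest into connected components, and collect equal irreducibles.

Every step is derivable. Each operation in Step 2b preserves (N1) and removes a bound symbol. The procedure therefore terminates in a normal form.

**Example.** In the anchored front-door graph, the observed distribution is $Q[X]\,Q[Z]\,Q[M]\,Q[A,Y]$. The inner sum in (2) becomes $\sum_aQ[A,Y]$. Since $A$ has no child in $\{A,Y\}$, this reduces to $Q[Y]$, whose symbols are $y,m,x$. Thus $z^*$ disappears, which is the Verma constraint. Both (2) and $P(y\mid\mathrm{do}(a_0))$ then have the normal form $\sum_{x,z,m}Q[X]\,Q[Z]\,Q[M]\,Q[Y]$.

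If the edge $A\to Y$ is added, the symbol $a$ cannot be summed out and $z^*$ remains. The next section shows that such a syntactic failure always comes with a counterexample.

## 4 Completeness and computational properties

### 4.1 Completeness

**Theorem 4.1 (Completeness of the do-calculus for identities).** *For every acyclic directed mixed graph, distinct normal forms are linearly independent over $\mathbb Q$, as functions of the positive model and the free symbols. In particular, every formula has exactly one normal form. For an expression $E$, the following are equivalent:*

1. *$E=0$ is valid.*
2. *After each formula in $E$ is normalized, the coefficients of each normal form sum to zero.*
3. *$E=0$ is derivable from (R1)–(R3).*

Since monomials in irreducibles are normal forms, the irreducibles are algebraically independent.

**Corollary 4.2 (Identification functionals and generalized independences).**

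1. *An observational formula identifies $P(y\mid\mathrm{do}(a),w)$ if and only if the two have the same normal form.*
2. *A formula is independent of a symbol $z$ in every positive model if and only if $z$ is not free in its normal form.*
3. *Every valid identity also holds on general state spaces, with sums replaced by integrals, if the reference measures are finite and the densities $k_v$ are bounded away from zero and infinity.*

Part 1 describes all formulas that identify an effect. Part 2 applies to arbitrary formulas, and not only to kernels obtained by the fixing operation of Richardson et al. (2023).

### 4.2 Complexity

**Theorem 4.3 (Complexity of verification).** *Let the input be $G$ and an explicit linear combination of formulas.*

1. *Validity is decidable in polynomial time with an oracle for graph isomorphism. It is therefore decidable in deterministic quasi-polynomial time.*
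2. *Graph isomorphism reduces in polynomial time to deciding whether an observational formula identifies $P(y\mid\mathrm{do}(a))$. This holds even for the graph $A\to Y$.*
3. *Fix $k$. If each formula has at most $k$ probability terms and at most $k$ summations over each vertex, validity is decidable in polynomial time.*

Part 3 covers the adjustment formula, the front-door formula and (2), with vertex sets of any size in the roles of treatment, mediator, anchor, covariate and outcome.

## 5 Influence functions and robustness

Estimating functions contain working models, which need not be related to the data distribution. To include them, consider finitely many sorts and finitely many *tables* $f$, each with a fixed list of argument sorts. An *interpretation* gives each sort a finite nonempty range and each table arbitrary positive entries.

*Table formulas* are built as before, with terms $f(x_1,\dots,x_r)$ as atoms. Their normal forms are defined by (N1)–(N3). They are computed by Step 2 without the operation for (N4).

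**Theorem 5.1 (Independence for unrestricted tables).** *Distinct table normal forms are linearly independent over $\mathbb Q$, as functions of the interpretation and the free symbols. Hence (R1) derives every valid identity between table expressions, and validity is decidable in polynomial time with an oracle for graph isomorphism.*

This is the main technical result, and Theorem 4.1 is deduced from it. We evaluate formulas in a ring of characteristic $p$ in which every block satisfies $F^p=1$. A denominator $F^{-m}$ can then be replaced by $p-m$ copies of $F$. Condition (N3) ensures that the resulting sum of products has no symmetry of order $p$, so it can be recognized by counting modulo $p$.

An arbitrary positive kernel can be written as $f(x,w)/\sum_{x'}f(x',w)$. Thus (1), with such a kernel for every observed and hidden variable, is a table formula.

Let $\psi$ be a target expression. Let $\varphi$ be an expression in the observation $x_V$, possibly containing working tables or working kernels. A *configuration* replaces some working functions by formulas for their correct values and leaves the others arbitrary.

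**Corollary 5.2 (Decidability of robustness and gradient identities).** *Each of the following properties, required on all finite state spaces, is decidable.*

1. *The estimating function $\varphi$ has mean $\psi$ in a given configuration.*
2. *An expression $\varphi$ with no working functions has mean zero and is a gradient of $\psi$ along all smooth perturbations of the kernels and hidden distributions in (1).*

Indicators such as $\mathbb I(A=a_0)$ are allowed as multipliers, since taking the mean replaces $a$ by $a_0$. Signed functions are allowed when they do not occur in denominators, since the identity is then polynomial in their entries.

### 5.1 The front-door one-step estimator

Consider the nonparametric model for $(X,A,M,Y)$, with propensity score $\pi(a\mid x)$, mediator kernel $f(m\mid a,x)$ and outcome regression $\mu(m,a,x)$. A subscript $0$ denotes evaluation at $a=a_0$. The front-door functional is $\psi=\sum_{x,a,m}P(x)\,\pi f_0\,\mu$.

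The sequential-regression estimator of Guo et al. (2026), written for a general finite treatment, averages

$$\tilde\gamma(X)+\tilde r\,(Y-\tilde\mu)+\frac{\mathbb I(A=a_0)}{\tilde\pi_0}\Big\{\sum_a\tilde\pi\tilde\mu-\tilde\gamma(X)\Big\}+\tilde\kappa(A,X)-\sum_a\tilde\pi\tilde\kappa .\tag{4}$$

The correct values of the working functions are

$$\tilde\pi=\pi,\qquad \tilde\mu=\mu,\qquad \tilde r=f_0/f,\qquad \tilde\gamma=\sum_{a,m}f_0\tilde\pi\tilde\mu,\qquad \tilde\kappa=\sum_mf_0\tilde\mu .$$

**Corollary 5.3 (Exact robustness of the front-door estimator).** *Expression (4) is unbiased in a configuration if and only if both of the following hold:*

1. *At least one of $\tilde\mu$ and $\tilde r$ is correct.*
2. *Either $\tilde\pi$ is correct, or both $\tilde\gamma$ and $\tilde\kappa$ are correct.*

Sufficiency of these four combinations is due to Guo et al. (2026). The normal forms show that the list is exhaustive.

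## 6 Discussion

For the formulas considered here, a causal graph implies exactly the identities that the do-calculus derives, and one normalization procedure decides them all. Theorem 5.1 applies to any model with a parameterization by unrestricted tables. Examples include undirected graphical models, stochastic interventions, and populations that share some of their mechanisms.

The results concern population identities. They complement work on estimation and efficiency in graphs with hidden variables (Bhattacharya, Nabi and Shpitser, 2022; Nabi, Guo and Liu, 2026; Wei, 2026), but do not select the most efficient functional.

Three restrictions remain. First, the models are strictly positive. Second, validity refers to all finite state spaces, and further identities can hold when a variable is known to be binary. Third, a linear combination may not appear in a denominator under a summation, which excludes, for example, inverse-variance weights. We do not know whether validity remains decidable when such denominators are allowed.

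## References

Babai, L. (2016). Graph isomorphism in quasipolynomial time. *STOC*.

Bhattacharya, R. and Nabi, R. (2022). On testability of the front-door model via Verma constraints. *UAI*.

Bhattacharya, R., Nabi, R. and Shpitser, I. (2022). Semiparametric inference for causal effects in graphical models with hidden variables. *J. Mach. Learn. Res.* 23.

Chaudhuri, S. and Vardi, M. Y. (1993). Optimization of real conjunctive queries. *PODS*.

Edwards, S. F. and Anderson, P. W. (1975). Theory of spin glasses. *J. Phys. F* 5.

Erdős, P., Lovász, L. and Spencer, J. (1979). Strong independence of graphcopy functions. In *Graph Theory and Related Topics*.

Evans, R. J. (2018). Margins of discrete Bayesian networks. *Ann. Statist.* 46.

Faben, J. and Jerrum, M. (2015). The complexity of parity graph homomorphism: an initial investigation. *Theory of Computing* 11.

Freni, F., Henckel, L. and Weichwald, S. (2026). Verifying formulas for interventional distributions. Preprint.

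Fulcher, I. R., Shpitser, I., Marealle, S. and Tchetgen Tchetgen, E. J. (2020). Robust inference on population indirect causal effects: the generalized front door criterion. *J. R. Stat. Soc. B* 82.

Furst, M., Hopcroft, J. and Luks, E. (1980). Polynomial-time algorithms for permutation groups. *FOCS*.

Guo, A., Benkeser, D. and Nabi, R. (2026). Flexible nonparametric inference for causal effects under the front-door model. *J. R. Stat. Soc. B*. arXiv:2312.10234.

Huang, Y. and Valtorta, M. (2006). Pearl's calculus of intervention is complete. *UAI*.

Ibeling, D., Icard, T. and Mossé, M. (2024). On probabilistic and causal reasoning with summation operators. *J. Logic Comput.*

Lovász, L. (1967). Operations with structures. *Acta Math. Acad. Sci. Hungar.* 18.

Nabi, R., Guo, A. and Liu, L. (2026). Toward a semiparametric efficiency theory under equality constraints in nested Markov models. arXiv:2608.24602.

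*Necessary and sufficient graphical conditions for front-door identification of interventional distributions* (2026). arXiv:2612.17270.

Pearl, J. (1995). Causal diagrams for empirical research. *Biometrika* 82.

Richardson, T. S., Evans, R. J., Robins, J. M. and Shpitser, I. (2023). Nested Markov properties for acyclic directed mixed graphs. *Ann. Statist.* 51.

Shpitser, I. and Pearl, J. (2006). Identification of joint interventional distributions in recursive semi-Markovian causal models. *AAAI*.

Shpitser, I., VanderWeele, T. and Robins, J. M. (2010). On the validity of covariate adjustment for estimating causal effects. *UAI*.

Tian, J. and Pearl, J. (2002). A general identification condition for causal effects. *AAAI*.

Tikka, S. and Karvanen, J. (2017). Simplifying probabilistic expressions in causal inference. *J. Mach. Learn. Res.* 18.

van der Zander, B., Bläser, M. and Liśkiewicz, M. (2023). The hardness of reasoning about probabilities and causality. *IJCAI*.

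Verma, T. and Pearl, J. (1990). Equivalence and synthesis of causal models. *UAI*.

Wei, H. (2026). Recursive-head geometry and order-free efficient inference in finite-state nested Markov models. arXiv:2609.17939.

---

# Supplementary Materials

Appendix S1 derives the district identities. Appendix S2 proves linear independence for tables, and Appendix S3 transfers it to causal graphs. Appendix S4 establishes the complexity bounds. Appendix S5 treats influence functions and robustness.

## S1 Details on the district identities

*Proof of Lemma 3.1.* Delete all edges with an arrowhead at $V\setminus C$. The vertices outside $C\cup\mathrm{pa}(C)$ become isolated, so Rule 3 gives

$$Q[C]=P(x_C\mid\mathrm{do}(x_{V\setminus C})).$$

Together with (R2), this proves (C1).

Suppose $v\in C$ has no child in $C$. Deleting also the edges with an arrowhead at $v$ isolates $v$. Marginalization followed by Rule 3 proves (C2).

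For (C3), use induction on $|C|$. Choose such a vertex $v$, and let $D$ be its district in $C$. We claim that

$$\frac{Q[C]}{Q[C\setminus\{v\}]}=P(x_v\mid\mathrm{do}(x_{V\setminus C}),x_{C\setminus\{v\}})=P(x_v\mid\mathrm{do}(x_{V\setminus D}),x_{D\setminus\{v\}})=\frac{Q[D]}{Q[D\setminus\{v\}]}.$$

The outer equalities follow from (R2) and (C2). The middle one is Rule 2 with $Z=C\setminus D$. In the graph for that rule, a path from $v$ first enters $Z$ along a directed edge whose tail lies in $(V\setminus C)\cup(D\setminus\{v\})$. That tail is a conditioned non-collider, so the path is blocked.

By induction, $Q[C\setminus\{v\}]/Q[D\setminus\{v\}]$ is the product of the factors of the other districts of $C$. This proves (C3). ∎

## S2 Details on linear independence for tables

In this appendix, blocks and normal forms are those of table formulas.

### S2.1 Replicas

A *flat formula* is a sum, over a finite set of symbols, of a product of atoms with nonzero integer exponents. Its bound symbols are its *nodes*. Two symbols are *adjacent* if they occur in a common atom. Connectivity always refers to paths through nodes. An *isomorphism* is a sort-preserving bijection of nodes that carries one product to the other, with free symbols held fixed.

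For a set $C$ of nodes, the *piece* at $C$ is the sum over $C$ of the product of the atoms that meet $C$, with their exponents. The free symbols of the piece are the *neighbors* of $C$. Sets with isomorphic pieces have the same cardinality and the same neighbors.

Call a normal form *$n$-bounded* if, at every level of nesting, each block has $|B|\le n$ and an exponent of absolute value at most $n$. Factors and partial sums of an $n$-bounded block are $n$-bounded. Fix a prime $p>2n$.

Define the flat *replica* $\overline F$ of a block (3) recursively. Keep $B$ and the atomic factors. Replace each block factor $H^e$, where $e<0$, by $p+e$ *copies* of $\overline H$ with disjoint fresh nodes. There are between $n+1$ and $p-1$ such copies.

For a normal form $N$, define $\overline N$ by keeping its atoms and replacing each block $F^e$ by $e$ copies of $\overline F$ if $e>0$, and by $p+e$ copies if $e<0$.

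Every atom of a copy contains a node of that copy, so atoms from different copies never cancel. Induction using (N2) gives the following facts.

- The replica $\overline F$ is connected and has the same free symbols as $F$.
- The components left after deleting $B$ are exactly the copies.
- The neighbors of a copy of $\overline H$ are the free symbols of $H$, and at least one of them lies in $B$.

### S2.2 Rigidity of replicas

**Lemma S1.** *Let $F$ and $F'$ be $n$-bounded blocks with outer summation sets $B$ and $B'$. Every isomorphism $\phi:\overline F\to\overline{F'}$ maps $B$ onto $B'$. If such an isomorphism exists, then $F=F'$.*

*Proof.* Define the size of a block as $|B|$ plus the sizes of its distinct block factors. We use induction on the larger of the two sizes.

Suppose some $v\in B$ has $\phi(v)\notin B'$. Then $\phi(v)$ lies in a copy of $\overline{H'}$ for a factor $H'$ of $F'$. Let $U$ be the preimage under $\phi$ of the free symbols of $H'$ that lie in $B'$. Then $|U|\le n$.

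The preimages of the copies of $\overline{H'}$ are components of $\overline F$ after deletion of $U$. There are at least $n+1$ of them, and their pieces are isomorphic. One of them, $C$, contains $v$. Since $|B|\le n$, another one, $C'$, is disjoint from $B$. Being connected, $C'$ lies inside a copy $D$ of $\overline H$ for some factor $H$ of $F$.

*Case 1: $C'\ne D$.* Since $D$ is connected, $C'$ has a neighbor $u\in D$. Then $u$ is also a neighbor of $C$. Hence $C$ contains a node of $D$ or a free symbol of $H$. As $C$ is connected and contains $v\notin D$, in either case it contains a free symbol $x$ of $H$.

There are at least $n+1$ copies of $\overline H$, so one of them is disjoint from $U$. That copy is connected and adjacent to $x$, so it lies in $C$. Therefore $|C|>|D|>|C'|$. This is impossible because the pieces at $C$ and $C'$ are isomorphic.

*Case 2: $C'=D$.* The piece at $C$ is isomorphic to $\overline H$. Its neighbors are the free symbols of $H$, so none of them lies in a copy. Put $S=C\cap B$, which is nonempty.

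Every copy that meets $C$, or is adjacent to $S$, lies wholly in $C$, since otherwise it would contain a neighbor of $C$. Conversely, every copy in $C$ is adjacent to $S$, because $C$ is connected. It follows that $S$ is connected in $F$ and that the piece at $C$ is $\overline{F_S}$.

Moreover, $S\ne B$, because $H$ has a free symbol in $B$ and that symbol is a neighbor of $C$. Thus $F_S$ and $H$ are blocks smaller than $F$ with isomorphic replicas. By induction $F_S=H$, contradicting (N3).

Both cases are impossible, so $\phi(B)\subseteq B'$. Applying the argument to $\phi^{-1}$ gives equality.

Rename symbols so that $\phi$ is the identity on $B$. The atoms with no node outside $B$ then agree, and these are the atomic factors of $F$ and $F'$. The map $\phi$ also matches the components left after deleting $B$. By induction, these components determine the block factors. The number of copies, $p+e$, determines each exponent. Hence $F=F'$. ∎

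**Lemma S2.** *Distinct $n$-bounded normal forms have non-isomorphic replicas. The order of the automorphism group of each replica is not divisible by $p$.*

*Proof.* The atoms of $\overline N$ that contain no node are the atomic factors of $N$. By Lemma S1, the components of $\overline N$ determine the blocks of $N$. Their multiplicities determine the exponents, since $p>2n$. This proves the first claim.

By Cauchy's theorem, it remains to show that an automorphism $\sigma$ with $\sigma^p=\mathrm{id}$ is the identity. Such a map acts trivially on any set of fewer than $p$ objects that it permutes.

First consider the replica of a block, and use induction on its size. By Lemma S1, $\sigma$ preserves $B$. Since $|B|<p$, it fixes $B$ pointwise. Again by Lemma S1, it permutes the copies of each block factor among themselves. There are fewer than $p$ of these, so it preserves each copy. By induction it is the identity on each copy.

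For a general normal form, $\sigma$ permutes the fewer than $p$ components that belong to each block. It therefore preserves each component and is the identity there. ∎

### S2.3 Proof of linear independence in Theorem 5.1

Suppose $\sum_jc_jN_j=0$ in every interpretation, where the $N_j$ are distinct normal forms and the $c_j$ are nonzero. We may take the $c_j$ to be integers. Choose $n$ so that every $N_j$ is $n$-bounded, and choose a prime $p>2n$ that divides no $c_j$. Index the forms so that $K=\overline{N_1}$ has the largest number of nodes.

*Step 1: Introduce weights.* Give each point $b$ of each range a weight $w_b$, and read $\sum_xF(x)$ as $\sum_bw_bF(b)$. The identity holds for positive integer weights, because $b$ can be replaced by $w_b$ points with the same table entries.

For fixed tables, the left side is a rational function of the weights, with denominator positive on the positive orthant. Its numerator vanishes at all positive integer points, and hence identically. The identity therefore holds for all positive weights. By continuity, it holds for nonnegative weights as long as each sort has a point of positive weight.

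*Step 2: Choose an interpretation.* The range of each sort consists of:

- a base point $*$, of weight $1$;
- a point for each node $k$ of $K$ of that sort, of weight $\varepsilon_k$;
- a point for each symbol of that sort that is free in some $N_j$, of weight $0$.

Each free symbol is assigned its own point. A table entry equals $1$ if any of its arguments is a base point. Every other entry is a separate variable, and we write $z$ for the collection of these variables.

Expand each formula as a Taylor series in $\varepsilon$ at zero. We claim that every block, at every assignment of its free symbols, has a series in $\mathbb Z[z^{\pm1}][[\varepsilon]]$ with constant term $1$.

Use induction on nesting. The block factors have such series, and so do their reciprocals. At $\varepsilon=0$, the only surviving summand sends all of $B$ to base points. In that summand every atomic factor equals $1$, by (N2). This proves the claim.

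The identity holds for all positive $z$ and $\varepsilon$. It therefore holds coefficientwise in $\mathbb Z[z^{\pm1}][[\varepsilon]]$.

*Step 3: Reduce modulo $p$.* Pass to the quotient ring

$$\mathcal R=\mathbb F_p[z^{\pm1}][\varepsilon]\big/(\varepsilon_k^2:\ k\text{ a node of }K).$$

Every block takes a value of the form $1+\sum_k\varepsilon_kr_k$. In characteristic $p$,

$$\Big(1+\sum_k\varepsilon_kr_k\Big)^p=1+\sum_k\varepsilon_k^pr_k^p=1 .$$

Thus $F^e=F^{p+e}$ in $\mathcal R$ for every block $F$. Applying this from the innermost blocks outward shows that $N_j$ and $\overline{N_j}$ have the same value. Hence

$$\sum_jc_j\overline{N_j}=0\quad\text{in }\mathcal R.\tag{S1}$$

*Step 4: Extract one coefficient.* Let $z^K$ be the Laurent monomial obtained from the product in $K$ by assigning every node its own point. Consider the coefficient of $z^K\prod_k\varepsilon_k$ in $\overline{N_j}$.

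A contributing assignment must use each point $k$ exactly once. Since $\overline{N_j}$ has no more nodes than $K$, the assignment is a bijection between their nodes. Its monomial is $z^K$ exactly when that bijection is an isomorphism.

By Lemma S2, the coefficient is zero for $j\ne1$. For $j=1$ it is $|\mathrm{Aut}(K)|$. Equation (S1) now gives $c_1|\mathrm{Aut}(K)|\equiv0\pmod p$, which contradicts Lemma S2 and the choice of $p$. ∎

Normalization of table formulas uses only (R1), so the completeness statement of Theorem 5.1 follows. The running time is established in Appendix S4.

## S3 Details on completeness for causal graphs

### S3.1 Translation to tables

Add a loop at each vertex to the set of bidirected edges, and introduce a *hidden sort* for each edge or loop $e$. For each vertex, introduce a table $f_v(x_v,x_{\mathrm{pa}(v)},(u_e)_{e\ni v})$. Put

$$n_v=\sum_{x_v}f_v,\qquad c_e=\sum_{u_e}1 .$$

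Every interpretation defines a positive model. Its hidden variables are uniform, and $k_v$ is the average of $f_v/n_v$ over the loop variable at $v$. By (1), each causal atom satisfies

$$Q[C]=q[C]\prod_{e\text{ meeting }C}c_e^{-1},\qquad q[C]=\sum_{(u_e):\,e\text{ meets }C}\ \prod_{v\in C}f_v\,n_v^{-1}.\tag{S2}$$

Define a map $\iota$ on causal irreducibles recursively. For an atom, put $\iota(Q[C])=q[C]$. For a block (3), make two replacements.

- Replace each factor $F_i$ of negative exponent by $\iota(F_i)$, keeping the exponent.
- Replace each atom $Q[C]$ of positive exponent $e$ by $e$ copies of the body of $q[C]$. Give each copy fresh hidden symbols, and add these to the summation set.

Call the hidden symbols of one such copy a *group*. Each group is connected, because $C$ is a district. Each $f_v$ and each $n_v$ in the copy has a free symbol in the group, because of the loop at $v$. No factor meets two groups. The map $\iota$ preserves free symbols, so no $\iota(F)$ has a free hidden symbol.

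**Lemma S3.** *The map $\iota$ is injective, and its values are table blocks different from every $c_e$.*

*Proof.* We recover $F$ from $\iota(F)$. If the outer summation set has no observed symbol, then $F$ is an atom, which can be read from the tables $f_v$.

Otherwise $F$ is a block, and $B$ consists of the observed symbols in that set. The groups are the components formed by the hidden symbols alone. They determine the atoms of positive exponent, with multiplicities. The block factors with no free hidden symbol are the $\iota(F_i)$ of negative exponent, and these determine the $F_i$ by induction. This proves injectivity.

No image equals $c_e$, since every image contains a table or an observed bound symbol. Conditions (N1) and (N2) follow from the construction. The factors are distinct by injectivity and by freshness of the groups.

It remains to check (N3). For $q[C]$, every partial sum has a hidden outer summation set, while the only block factors $n_v$ sum over an observed symbol. So (N3) holds.

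Now let $F$ be a causal block. Suppose that the partial sum of $\iota(F)$ at a connected set $S$ equals one of its factors.

*Case 1: the factor is some $n_v$.* Then $S=\{x\}$, where $x$ has sort $v$ and occurs in just one factor, a table $f_v$. In $F$, the symbol $x$ therefore occurs only in one atom $Q[C]$ of exponent one, and $v\in C$ has no child in $C$. This contradicts (N4).

*Case 2: the factor is some $\iota(F_j)$.* Then the partial sum has no free hidden symbol. So $S$ contains every group that it meets or is adjacent to. Let $S_0$ be the set of observed symbols in $S$.

If $S_0$ is empty, $S$ is a single group. The partial sum is then $\iota(F_i)$ for an atom $F_i$ of positive exponent. Injectivity gives $F_i=F_j$, which is impossible because $e_j<0$.

If $S_0$ is nonempty, connectivity shows that $S$ consists of $S_0$ and exactly the groups of the positive atoms that meet $S_0$. It also shows that $S_0$ is connected in $F$. The partial sum is then $\iota(F_{S_0})$. Injectivity gives $F_{S_0}=F_j$, contradicting (N3) for $F$. ∎

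### S3.2 Proofs of Theorem 4.1 and Corollary 4.2

The blocks $c_e$ have no free symbols, so they can be moved outside every sum. By (S2), the value of a causal normal form $N=\prod_iF_i^{e_i}$ in the model above is

$$\prod_i\iota(F_i)^{e_i}\prod_ec_e^{\,m_e(N)}$$

for some integers $m_e(N)$. By Lemma S3, this is a table normal form, and it determines $N$.

A linear relation among distinct causal normal forms would therefore give one among distinct table normal forms. Appendix S2 rules this out. This proves linear independence, and hence uniqueness of normal forms.

Normalization preserves values, so statement 1 of Theorem 4.1 implies statement 2. Normalization is derivable, so statement 2 implies statement 3. Soundness shows that statement 3 implies statement 1. ∎

Part 1 of Corollary 4.2 is a special case of the theorem. For part 2, let $z'$ be a fresh symbol. A formula with normal form $N(z)$ is independent of $z$ exactly when $N(z)=N(z')$ is valid. By uniqueness, this happens exactly when $z$ is not free in $N$.

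For part 3, define the densities by (1), with integrals in place of sums. Every formula is then bounded away from zero and infinity. Fubini's theorem gives (R1), (R2) and (C1)–(C3). These are the only rules used in normalization, so every formula still equals its normal form. ∎

## S4 Details on computational complexity

We use two published results. Graph isomorphism is decidable in quasi-polynomial time (Babai, 2016). For vertex-colored graphs whose color classes have bounded size, it is decidable in polynomial time (Furst, Hopcroft and Luks, 1980).

*Proof of Theorem 4.3, part 1.* Store products as lists of factors with exponents $\pm1$. Step 1 produces a formula of polynomial size. In this representation, Steps 2a and 2c only move factors and summations. No later step increases the number of bound symbols, or the sum of $|C|$ over occurrences of atoms $Q[C]$. Sizes therefore remain polynomial. Each cancellation in Step 2b removes a bound symbol, so there are polynomially many such operations.

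Partial sums need not be enumerated. If $F_S=F_j$, then the symbols of $B\setminus S$ joined to $S$ are exactly the free symbols of $F_j$ in $B$. So $S$ is a component of $B$ after those symbols are deleted. This leaves at most $|B|$ candidates for each $j$. Condition (N4) is checked directly.

The only remaining operation is to compare irreducibles up to renaming. Encode each one as a colored directed graph:

- There is a vertex for each symbol and for each occurrence of an atom or block.
- A block points to its bound symbols and to its factors, and an atom points to its symbols.
- Bound symbols are colored by sort, and each free symbol has its own color.
- An occurrence of $Q[C]$ is colored by $C$ and its sign. A block is colored by its sign and the set of sorts in its outer summation set.

Two irreducibles agree exactly when their encodings are isomorphic. This proves part 1. The argument also applies to table formulas, after labeling the edges from an atom by argument position. This completes the proof of Theorem 5.1.

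*Part 2.* Let $H$ be a simple graph without isolated vertices. Take a treatment symbol $a_i$ for each vertex and an outcome symbol $y_e$ for each edge. Define

$$T_H=\sum_{(a_i),(y_e)}\ \prod_{e=\{i,j\}}P(a_i,y_e)\,P(a_j,y_e).$$

In the graph $A\to Y$, we have $P(a,y)=Q[A]\,Q[Y]$. Every bound symbol of $T_H$ occurs in at least two distinct atoms, and there are no denominators. So no cancellation applies.

The normal form of $T_H$ has one block for each component of $H$, counted with multiplicity. It determines $H$ up to isomorphism. By Theorem 4.1, the formula

$$P(y\mid a)\,T_H/T_{H'}$$

identifies $P(y\mid\mathrm{do}(a))$ if and only if $H$ and $H'$ are isomorphic. Isolated vertices in a general instance can be counted and removed beforehand.

*Part 3.* After Step 1, a formula has at most $3k$ bound symbols of each sort. Each vertex belongs to $C$ for at most $2k$ occurrences of atoms $Q[C]$. Neither bound increases during normalization. Every color class in the encodings therefore has size at most $3k$, and each comparison takes polynomial time. ∎

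## S5 Details on influence functions and robustness

*Proof of Corollary 5.2.* Express all kernels as normalized tables, and substitute the correct working functions specified by the configuration. Unbiasedness becomes the table identity

$$\sum_{x_V}\varphi(x_V)P(x_V)=\psi ,$$

which Theorem 5.1 decides. The mean-zero condition is of the same kind.

For the gradient property, replace one table $f$ by $f+th$, where $h$ is a new table. By the product and quotient rules, the derivative of any formula at $t=0$ is a table expression that is linear in $h$. The gradient property is the finite family of identities

$$\frac{d}{dt}\psi_{f+th}\Big|_{t=0}=\sum_{x_V}\varphi(x_V)\,\frac{d}{dt}P_{f+th}(x_V)\Big|_{t=0},$$

one for each $f$. Positive tables $h$ span all directions, so Theorem 5.1 decides each identity. ∎

*Proof of Corollary 5.3.* The bias of (4) is $T_1+T_2-T_3+T_4-T_5+T_6-T_7-\psi$, where

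$$T_1=\sum_xP(x)\tilde\gamma,\qquad T_2=\sum_{x,a,m}P(x)\pi f\tilde r\mu,\qquad T_3=\sum_{x,a,m}P(x)\pi f\tilde r\tilde\mu,$$

$$T_4=\sum_{x,a,m}P(x)\frac{\pi_0}{\tilde\pi_0}f_0\tilde\pi\tilde\mu,\qquad T_5=\sum_xP(x)\frac{\pi_0}{\tilde\pi_0}\tilde\gamma,$$

$$T_6=\sum_{x,a}P(x)\pi\tilde\kappa,\qquad T_7=\sum_{x,a}P(x)\tilde\pi\tilde\kappa .$$

For sufficiency, the terms cancel in pairs.

| Correct functions | Equalities |
|---|---|
| $\tilde\mu,\tilde\pi$ | $T_2=T_3,\ T_1=T_5,\ T_6=T_7,\ T_4=\psi$ |
| $\tilde r,\tilde\pi$ | $T_2=\psi,\ T_1=T_5,\ T_6=T_7,\ T_4=T_3$ |
| $\tilde\mu,\tilde\gamma,\tilde\kappa$ | $T_2=T_3,\ T_4=T_5,\ T_1=T_7,\ T_6=\psi$ |
| $\tilde r,\tilde\gamma,\tilde\kappa$ | $T_2=\psi,\ T_4=T_5,\ T_1=T_7,\ T_6=T_3$ |

For necessity, Theorem 5.1 requires each term to have the same normal form as some term of the opposite sign.

Suppose $\tilde r$ is arbitrary. Only $T_2$ and $T_3$ involve it, so they must agree. This forces $\tilde\mu$ to be correct.

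Suppose $\tilde\pi$ is arbitrary. Only $T_4$ and $T_5$ contain its table at $a_0$ with a negative exponent, so they must agree. This forces $\tilde\gamma$ to be correct. If $\tilde\kappa$ were also arbitrary, only $T_6$ and $T_7$ would involve it. These terms differ, because only $T_7$ involves $\tilde\pi$. Hence $\tilde\kappa$ must be correct as well. ∎
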